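# The Harris criterion for pinning of random polymers with an arbitrary excursion law

Claude

*Autonomous unpublished manuscript*

**Abstract.** A directed polymer collects i.i.d. random charges at the points of a renewal process with excursion law $K$. The disorder is called relevant when the quenched and annealed critical curves differ. We decide relevance at weak disorder with no assumption on $K$. If $\sum_x K(x)^\theta=\infty$ for all $\theta<1$, then the disorder is never relevant. Otherwise it is relevant at every temperature if and only if two independent copies of the renewal process meet infinitely often. This proves a conjecture of Cheliotis and den Hollander, which Berger and Lacoin had settled for regularly varying $K$. When $K$ has a moment of some positive order, we also locate the critical temperature up to a constant factor and bound the gap between the two curves from both sides. The proofs apply to directed random walks in any dimension. As an application, the FIGARCH equation with memory parameter at least $\frac12$ has a strictly stationary solution for every nondegenerate noise.

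*Keywords:* random polymer, pinning, disorder relevance, Harris criterion, Rényi entropy, ARCH($\infty$) process.

## 1. Introduction and main results

### 1.1. Introduction

*I. Model.* Fix $d\in\mathbb N_0$. The first coordinate of $x\in\mathbb Z^{1+d}$ is written $t(x)$ and called its height. Let $K$ be any probability distribution on $\{x: t(x)\ge1\}$. Let $\tau=(\tau_i)_{i\in\mathbb N_0}$ be the random walk with step law $K$ and $\tau_0=0$, with law $\mathbf P$ and expectation $\mathbf E$. We identify $\tau$ with its range and put $u(x):=\mathbf P(x\in\tau)$.

The charges $\omega=(\omega_x)_{x\in\mathbb Z^{1+d}}$ are i.i.d., with law $\mathbb P$, mean $0$, variance $1$ and
$$M(\lambda):=\mathbb E(e^{\lambda\omega_0})<\infty\qquad\forall\lambda\in\mathbb R.\tag{1.1}$$
For $\beta>0$ and $h\in\mathbb R$, the partition sum is
$$Z_n:=\mathbf E\Big(\exp\Big[\sum_{i:\,t(\tau_i)<n}(\beta\omega_{\tau_i}-h)\Big]\,1_{\{t(\tau_i)=n\text{ for some }i\}}\Big).\tag{1.2}$$

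**Remark 1.1.** For $d=0$ this is the random pinning model of [7], with $\tau$ the set of contacts between polymer and interface. When $t(\tau_1)\equiv1$ it is the directed polymer in a random environment with a general reference walk. When $d=1$ and both coordinates of $\tau_1$ are positive, it is the generalized Poland–Scheraga model with one end free. Nothing is lost by taking $d=0$ on a first reading.

*II. Free energy and phase transition.* The quenched free energy is
$$f^{\rm que}(\beta,h):=\limsup_{n\to\infty}\frac1n\log Z_n.$$
A path visits each site at most once, so changing finitely many charges changes $Z_n$ by a bounded factor. Hence $f^{\rm que}$ is a.s. constant. The quenched critical curve is
$$h_c^{\rm que}(\beta):=\inf\{h: f^{\rm que}(\beta,h)\le0\}.$$
Replacing $Z_n$ by $\mathbb E(Z_n)$ gives the annealed critical curve $h_c^{\rm ann}(\beta)=\log M(\beta)$. Markov's inequality and the Borel–Cantelli lemma give
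$$\Delta(\beta):=h_c^{\rm ann}(\beta)-h_c^{\rm que}(\beta)\ge0.$$
The disorder is *relevant* at $\beta$ if $\Delta(\beta)>0$, and *irrelevant* otherwise. We write $\beta_c:=\inf\{\beta>0:\Delta(\beta)>0\}$.

### 1.2. Main results

*I. Notation.* Let
$$U(\ell):=\sum_{0\le t(x)\le\ell}u(x),\qquad \chi(\ell):=\sum_{1\le t(x)\le\ell}u(x)^2,\qquad \chi:=\lim_{\ell\to\infty}\chi(\ell).$$
Thus $U(\ell)$ is the mean number of points of $\tau$ up to height $\ell$. The quantity $\chi$ is the mean number of points, other than $0$, shared by two independent copies of $\tau$. It is infinite exactly when the copies meet infinitely often.

Put $\xi_x:=e^{\beta\omega_x}/M(\beta)$ and
$$\sigma^2:=\operatorname{Var}(\xi_0),\qquad b:=\mathbb E|\xi_0-\operatorname{median}(\xi_0)|.\tag{1.3}$$
As $\beta\downarrow0$ we have $\sigma\sim\beta$ and $b\sim\beta\,\mathbb E|\omega_0-\operatorname{median}(\omega_0)|$.

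Two conditions on $K$ will appear:

- **(R)** $\sum_xK(x)^\theta<\infty$ for some $\theta<1$.
- **(M$_a$)** $\mathbf E\|\tau_1\|^a<\infty$, where $a\in(0,1]$.

Condition (R) says that $K$ has a finite Rényi entropy of some order below $1$. By Hölder's inequality, (M$_a$) implies (R).

*II. Theorems.* The first theorem covers every $K$.

**Theorem 1.2.** *For every $K$ and every charge distribution satisfying (1.1), exactly one of the following cases occurs.*

(i) *Condition (R) fails. Then $\Delta(\beta)=0$ for all $\beta>0$.*

(ii) *Condition (R) holds and $\chi<\infty$. Then $\Delta(\beta)=0$ whenever $\sigma^2\chi<1$. In particular, $\beta_c>0$.*

(iii) *Condition (R) holds and $\chi=\infty$. Then $\Delta(\beta)>0$ for all $\beta>0$.*

The second theorem is a converse of (ii), up to a constant that does not depend on the details of $K$.

**Theorem 1.3.** *There is an $A=A(a,d)<\infty$ such that, for every $K$ satisfying (M$_a$),*
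$$b^2\chi>A\quad\Longrightarrow\quad\Delta(\beta)>0.$$
*Consequently, for a fixed charge distribution, $\beta_c\asymp\chi^{-1/2}$ as $\chi\to\infty$, uniformly over such $K$.*

For the third theorem suppose that $\chi=\infty$, and put
$$\ell(s):=\min\{\ell:\chi(\ell)\ge s\},\qquad \mathcal N(s):=U(\ell(s)).$$
So $\mathcal N(s)$ is the number of steps that two copies need in order to meet $s$ times on average.

**Theorem 1.4.** *Assume (M$_a$) and $\chi=\infty$. For every $\varepsilon>0$ there are $A,c,C\in(0,\infty)$ such that, for all small $\beta$,*
$$c\,\mathcal N(A\beta^{-2})^{-1-\varepsilon}\le\Delta(\beta)\le C\,\mathcal N(\tfrac12\beta^{-2})^{-1}.\tag{1.4}$$

*III. Corollaries.* Let $d=0$. The standing assumption of [7] is
$$\lim_{n\to\infty}\frac{\log K(n)}{\log n}=-(1+\alpha),\qquad\alpha\in[0,\infty).\tag{1.5}$$
Part (i) of the next corollary is the conjecture that closes Section 1.2 of [7].

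**Corollary 1.5.** *Assume (1.5).*

(i) *If $\alpha>0$ and $\chi=\infty$, then $\beta_c=0$ for every charge distribution.*

(ii) *If $\alpha>\frac12$, then $\Delta(\beta)=\beta^{2\bar\alpha/(2\bar\alpha-1)+o(1)}$ as $\beta\downarrow0$, where $\bar\alpha:=\alpha\wedge1$.*

The second corollary concerns the integrated ARCH($\infty$) equation
$$X_n=z_n\sqrt{v_n},\qquad v_n=a_0+\sum_{j\ge1}K(j)X_{n-j}^2,\qquad n\in\mathbb Z.\tag{1.6}$$
Here $a_0>0$, and the $z_n$ are i.i.d. with $\mathbb E(z_0^2)=1$. The noise is *nondegenerate* if $z_0^2$ is not constant. The FIGARCH model of [4] with memory parameter $\alpha\in(0,1)$ is the case $\sum_jK(j)s^j=1-(1-s)^\alpha$.

**Corollary 1.6.** *Assume (R). Then (1.6) has a strictly stationary solution for every nondegenerate noise if and only if $\chi=\infty$. For FIGARCH:*

(i) *A solution exists for every nondegenerate noise when $\alpha\in[\frac12,1)$. For each such noise, a solution also exists for all $\alpha<\frac12$ close enough to $\frac12$.*

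(ii) *No solution exists when $\alpha<\frac12$ and $\operatorname{Var}(z_0^2)\,[\Gamma(1-2\alpha)\Gamma(1-\alpha)^{-2}-1]<1$. For Gaussian noise this includes all $\alpha\le\frac13$.*

### 1.3. Discussion

*I. Earlier work.* The Harris criterion [14] predicts that $\alpha=\frac12$ separates irrelevant from relevant disorder. For $d=0$ and regularly varying $K$, the following is known.

- Weak disorder is irrelevant when $\chi<\infty$ (Alexander [1], Toninelli [19], Lacoin [17]).
- All disorder is irrelevant when $\alpha=0$ (Alexander and Zygouras [3]).
- All disorder is relevant when $\alpha>\frac12$ (Derrida, Giacomin, Lacoin and Toninelli [10], Alexander and Zygouras [2]).
- For $\alpha=\frac12$, Giacomin, Lacoin and Toninelli [12] proved relevance under a condition on the slowly varying factor. Berger and Lacoin [5] then proved it whenever $\chi=\infty$, and found the sharp asymptotics of $\log\Delta(\beta)$.

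Cheliotis and den Hollander [7] assumed only (1.5). From a variational formula for $h_c^{\rm que}$ they obtained irrelevance when $\alpha=0$ and when $\sigma^2\chi<1$. They conjectured Corollary 1.5(i).

For the directed polymer in a random environment, Junk and Lacoin [16] proved the conclusion of Theorem 1.2(iii) under (M$_a$). They also gave a walk without moments for which it fails.

*II. What is added here.* Theorem 1.2 removes every hypothesis on $K$. It also identifies the condition that has to accompany $\chi=\infty$. This is the entropy condition (R), which does not depend on where the mass of $K$ is located. Theorems 1.3 and 1.4 express $\beta_c$ and $\Delta$ through $U$ and $\chi$ alone.

There are limits to what is proved. For regularly varying $K$, Theorem 1.2 was known, and the asymptotics in [2, 5, 10] are sharper than (1.4). We do not address the critical exponent of the free energy.

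**Remark 1.7.** Condition (R) cannot be replaced by a moment condition. Take $d=0$, $n_1=2$, $n_{j+1}=2^{n_j^4}$, and $K(n_j)$ proportional to $1/\log n_j$. Then (R) holds and $K$ has no moment of positive order. By (6.1) below, $\chi(n_j^4)\ge cn_j^2$. Hence the disorder is relevant for all $\beta$.

**Remark 1.8.** Under (R), Gaussian disorder is relevant for large $\beta$. Indeed $\mathbb E(\xi_0^\theta)\sum_xK(x)^\theta\to0$, so the fractional moment bound of Toninelli [20] applies; this is the first display in Step 3 of Section 4 with $N=1$. Thus (i) is the only case in which no disorder is ever relevant.

**Remark 1.9.** Whether the FIGARCH equation has a stationary solution has been a standing question since [4]. Douc, Roueff and Soulier [11] obtained one for $\alpha$ close to $1$. Giraitis, Surgailis and Škarnulis [13] constructed solutions with $a_0=0$ under the second moment condition in Corollary 1.6(ii). To our knowledge, the link with disorder relevance has not been used before. Once it is made, the case $\alpha\geq\frac12$ can also be approached through [5].

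**Remark 1.10.** The proofs borrow several ideas.

- Multilinear test statistics come from [12, 5]. Our second moment bound extends the linear test of Harris and Keane [15].
- The finite-volume fractional moment criterion is due to Comets and Vargas [9].
- Looking for one polynomially rare event in a window of logarithmic length, and the inequality (4.3), are taken from [16].
- The Fourier argument in Section 3 is of a type that is standard in inverse Littlewood–Offord theory [18].
- Section 5 uses the martingale decomposition of [8] and the rare stretch strategy of [6].

### 1.4. Outline

Section 2 constructs a test that detects a trajectory hidden in the charges. Section 3 confines the walk to a set of polynomial size. Section 4 combines the two and proves relevance. Section 5 proves irrelevance, and Section 6 proves the corollaries.

## 2. A test for a hidden trajectory

In Sections 2–4, $(\xi_x)$ may be any i.i.d. field of nonnegative, nonconstant random variables with mean $1$. The number $b$ is still defined by (1.3).

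Enlarge the probability space by signs $\eta_x\in\{-1,1\}$, with the pairs $(\xi_x,\eta_x)$ i.i.d. The sign is $1$ when $\xi_x$ is above its median and $-1$ when it is below. Ties are broken at random so that $\mathbb E(\eta_x)=0$. Then $\mathbb E(\xi_x\eta_x)=b\in(0,1]$.

The *planted law* $\widetilde{\mathbb P}$ is defined as follows. Sample $\tau$. Given $\tau$, the pairs $(\xi_x,\eta_x)$ are independent. At $\tau_1,\tau_2,\dots$ their law is tilted by the density $\xi_x$, and elsewhere it is unchanged. So, given $\tau$, the sign $\eta_x$ has mean $b\,1_{\{x\in\tau\}}$ for $x\ne0$.

**Lemma 2.1.** *Let $k,\ell\in\mathbb N$ and $b^2\chi(\ell)\ge2$. There is an event $H$, depending only on the signs at heights $1,\dots,k\ell$, such that*
$$\mathbb P(H)\le4\big(\tfrac12b^2\chi(\ell)\big)^{-k},\qquad\widetilde{\mathbb P}(H)\ge\tfrac14\,36^{-k}.$$

*Proof.* Let $V$ be the restriction of $u$ to a finite subset of $\{1\le t\le\ell\}$, chosen so that $v:=\sum_xV(x)^2\ge\frac12\chi(\ell)$. Then $b^2v\ge1$. With $x_0:=0$, put
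$$X:=\sum_{x_1,\dots,x_k}\ \prod_{i=1}^kV(x_i-x_{i-1})\,\eta_{x_i},\qquad H:=\{X\ge\tfrac12(bv)^k\}.$$

Heights increase strictly along a chain $(x_1,\dots,x_k)$, so different chains are different sets. Hence $\mathbb E(X^2)=v^k$, and Chebyshev's inequality gives the first bound.

The renewal property gives $\widetilde{\mathbb E}(X)=(bv)^k$. By the Paley–Zygmund inequality, the second bound follows from
$$\widetilde{\mathbb E}(X^2)\le36^k(bv)^{2k}.\tag{2.1}$$

To prove (2.1), first note that for any $c$ and any set $I$ of $\ell$ consecutive heights,
$$\sum_{t(x)\in I}u(x-c)^2\le1+\chi(\ell)\le4v.$$
Indeed, the sum is the mean number of common points with height in $I$ of two independent walks started at $c$, and we may restart both walks at the first such point. By the Cauchy–Schwarz inequality, for all $a,a',c$,
$$\sum_xV(x-a)u(x-c)\le2v,\qquad\sum_xV(x-a)V(x-a')\le v.\tag{2.2}$$

Now expand $X^2$ as a sum over pairs of chains $B,B'$. Since $\eta_x^2=1$, a pair contributes its two products of $V$'s times
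$$b^{|B\triangle B'|}\,\mathbf P(B\triangle B'\subset\tau).$$
This vanishes unless the points of $B\cup B'$ have distinct heights. List these points by height, and label each as belonging to $B$ only, to $B'$ only, or to both. There are at most $9^k$ sequences of labels.

Fix one sequence and sum over the positions of the points, starting from the highest.

- A point $x$ of both chains carries a factor $V(x-a)V(x-a')$, where $a,a'$ are its predecessors in $B,B'$. By (2.2), its sum is at most $v\le(bv)^2$.
- A point $x$ of one chain carries a factor $b\,V(x-a)u(x-c)$. Here $a$ is its predecessor in that chain, and $c$ is its predecessor in $(B\triangle B')\cup\{0\}$. By (2.2), its sum is at most $2bv$.

Each sequence of labels therefore contributes at most $(2bv)^{2k}$, which proves (2.1). ∎

The power of this test decays at the universal rate $\log 36$ per link. Its false positive probability decays at a rate that tends to infinity with $b^2\chi(\ell)$. This will be enough as long as only polynomially many sites have to be tested.

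## 3. Confinement to a set of polynomial size

Write $p_N(x):=\mathbf P(\tau_N=x)$.

**Definition 3.1.** An integer $N$ is *$(D,\theta)$-confined* if there is a set $\mathcal A$ with $|\mathcal A|\le N^D$ such that
$$\mathbf P(\tau_0,\dots,\tau_N\in\mathcal A)\ge1-\frac1N,\qquad\sum_{x\notin\mathcal A}p_N(x)^\theta\le\frac14.$$

**Lemma 3.2.** *The following statements hold for each $\theta<1$ close enough to $1$.*

(i) *Under (M$_a$), all large $N$ are $(D,\theta)$-confined, with $D=5(d+1)/a$.*

(ii) *If (R) holds and $\chi=\infty$, then infinitely many $N$ are $(30,\theta)$-confined.*

*Proof.* (i) Let $\mathcal A$ be the ball of radius $R=N^{4/a}$. We have $\mathbf E\max_{i\le N}\|\tau_i\|^a\le N\,\mathbf E\|\tau_1\|^a$, so Markov's inequality gives the first requirement. By Hölder's inequality,
$$\sum_{\|x\|>R}p_N(x)^\theta\le(\mathbf E\|\tau_N\|^a)^\theta\Big(\sum_{\|x\|>R}\|x\|^{-a\theta/(1-\theta)}\Big)^{1-\theta}\le CN R^{-a\theta+(d+1)(1-\theta)}.$$
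For $\theta$ close to $1$, the right side is at most $CNR^{-a/2}=C/N$.

(ii) The proof has three steps.

*Step 1: A seminorm.* Since $u=\sum_np_n$ is not square summable, there are infinitely many $n$ with $\|p_n\|_2^2\ge n^{-3}$. Fix a large such $n$. Let $\widehat K$ be the characteristic function of $K$ on the torus, equipped with normalized Haar measure. Put
$$B:=\{s:1-|\widehat K(s)|^2\le4n^{-1}\log n\}.$$
We have $\int|\widehat K|^{2n}\ge n^{-3}$, while $|\widehat K|^{2n}\le n^{-4}$ off $B$. Hence $|B|\ge\frac12n^{-3}$. Define
$$\|y\|_B^2:=\frac1{|B|}\int_B|1-e^{is\cdot y}|^2\,ds,\qquad\mathcal D:=\{y:\|y\|_B\le1\}.$$
The function $\|\cdot\|_B$ satisfies the triangle inequality. For $y\in\mathcal D$, the average of $\cos(s\cdot y)$ over $B$ is at least $\frac12$. Parseval's identity, applied to $1_B/|B|$, therefore gives
$$|\mathcal D|\le4/|B|\le8n^3.$$

*Step 2: Most steps are small in this seminorm.* For two independent steps, $\mathbf E\|\tau_1-\tau_1'\|_B^2\le8n^{-1}\log n$. So there is a $y_0$ with $\mathbf E\|\tau_1-y_0\|_B^2\le8n^{-1}\log n$.

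Let $N:=\lfloor n^{1/9}\rfloor$. Call a step $y$ *bad* if $\|y-y_0\|_B>1/N$, and *good* otherwise. A step is bad with probability at most $8N^2n^{-1}\log n\le N^{-6}$. Any sum of $i\le N$ good steps lies in $iy_0+\mathcal D$. Take
$$\mathcal A:=\bigcup_{i=0}^N(iy_0+\mathcal D).$$
Then $|\mathcal A|\le N^{30}$, and the first requirement holds.

*Step 3: The bad steps.* Take $\theta$ so close to $1$ that $\sum_yK(y)^{2\theta-1}<\infty$. By the Cauchy–Schwarz inequality,
$$r:=\sum_{y\text{ bad}}K(y)^\theta\le CN^{-3}.$$
If $\tau_N\notin\mathcal A$, then at least one step is bad. Split $p_N(x)$ according to the indices and values of the bad steps, and use $(\sum a_i)^\theta\le\sum a_i^\theta$. Given these data, $\tau_N$ ranges over a translate of $\mathcal D$. A subprobability vector on $\mathcal D$ has sum of $\theta$th powers at most $|\mathcal D|^{1-\theta}$. Hence
$$\sum_{x\notin\mathcal A}p_N(x)^\theta\le|\mathcal D|^{1-\theta}\big[(1+r)^N-1\big]\le CN^{30(1-\theta)-2}.$$
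This tends to $0$ when $\theta$ is close to $1$. ∎

## 4. Disorder relevance: Proof of Theorems 1.2(iii) and 1.3 and the lower bound in Theorem 1.4

Let
$$W_N(x):=\mathbf E\Big(\prod_{i=1}^N\xi_{\tau_i}\,1_{\{\tau_N=x\}}\Big),\qquad W_N:=\sum_xW_N(x).$$
With $\delta:=\log M(\beta)-h$, we have $\sum_{n\ge1}Z_n=e^\delta\xi_0\sum_{N\ge0}e^{\delta N}W_N$. Therefore
$$\sum_Ne^{\delta N}W_N<\infty\ \text{ a.s.}\quad\Longrightarrow\quad\Delta(\beta)\ge\delta.\tag{4.1}$$

**Proposition 4.1.** *Let $D\ge1$, $\varepsilon\in(0,\frac15)$ and $\theta\in(0,1)$ satisfy $D(1-\theta)<\varepsilon\theta$. Put $A:=2\cdot36^{(2D+2)/\varepsilon}$. There is an $N_0=N_0(D,\varepsilon,\theta)$ with the following property. Suppose that $N\ge N_0$ is $(D,\theta)$-confined and that, for some $\ell$,*
$$b^2\chi(\ell)\ge A,\qquad U(\ell)\le N^{1-4\varepsilon}.$$
*Then $\sum_ne^{\delta n}W_n<\infty$ a.s. for all $\delta<N^{-1}\log2$.*

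*Proof.* Let $\mathcal A$ be as in Definition 3.1. Let $H$ be the event of Lemma 2.1 with $k:=\lfloor\varepsilon\log N/\log36\rfloor$. For large $N$,
$$\mathbb P(H)\le4N^{-2D-1},\qquad\widetilde{\mathbb P}(H)\ge\tfrac14N^{-\varepsilon}.$$
Call a site $y$ *hot* if the translate of $H$ by $y$ occurs. Let $E$ be the event that some site of $\mathcal A$ is hot. A union bound gives
$$|\mathcal A|\,\mathbb P(E)\le4/N.\tag{4.2}$$

*Step 1: A planted trajectory produces a hot site.* The measure $\widetilde{\mathbb P}_N:=W_N\cdot\mathbb P$ is the law of the environment when only the sites $\tau_1,\dots,\tau_N$ are tilted. Couple it with $\widetilde{\mathbb P}$ so that the two environments differ only at the sites $\tau_i$ with $i>N$.

Put $y_1:=0$, and let $y_{j+1}$ be the first point of $\tau$ with height above $t(y_j)+k\ell$. By the renewal property, under $\widetilde{\mathbb P}$ the events $\{y_j\text{ is hot}\}$ are independent, each with probability $\widetilde{\mathbb P}(H)$. With $m:=\lfloor N^{2\varepsilon}\rfloor$, the probability that none of $y_1,\dots,y_m$ is hot is at most $e^{-N^\varepsilon/5}$.

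The number of steps needed to reach $y_{m+1}$ has mean
$$mU(k\ell)\le mkU(\ell)\le kN^{1-2\varepsilon}.$$
For large $N$ it therefore exceeds $N$ with probability at most $N^{-\varepsilon}$. When it does not, the first $m$ tests have the same outcomes in the two environments. Finally, $\tau_0,\dots,\tau_N$ lie in $\mathcal A$ except with probability $1/N$. Hence
$$\widetilde{\mathbb P}_N(E^c)\le3N^{-\varepsilon}.$$

*Step 2: A fractional moment.* Use Hölder's inequality on $E$ and Jensen's inequality on $E^c$. Since $\mathbb E(W_N)=1$, this gives
$$\mathbb E(W_N^\theta)\le\mathbb P(E)^{1-\theta}+\widetilde{\mathbb P}_N(E^c)^\theta.\tag{4.3}$$
Moreover, $\sum_{x\in\mathcal A}W_N(x)^\theta\le|\mathcal A|^{1-\theta}W_N^\theta$, and $\mathbb E[W_N(x)^\theta]\le p_N(x)^\theta$ for every $x$. Combining these bounds with (4.2) and Step 1, we get, for $N\geq N_0$,
$$\sum_x\mathbb E[W_N(x)^\theta]\le(4/N)^{1-\theta}+3N^{D(1-\theta)-\varepsilon\theta}+\tfrac14\le\tfrac12.$$

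*Step 3: Iteration.* Split $W_n$ according to the values of $\tau_N,\tau_{2N},\dots$. The resulting factors depend on disjoint ranges of heights, so they are independent. Consequently,
$$\mathbb E(W_n^\theta)\le\Big(\sum_x\mathbb E[W_N(x)^\theta]\Big)^{\lfloor n/N\rfloor}\le2^{-\lfloor n/N\rfloor}.$$
Thus $\sum_ne^{\delta n}W_n$ has a finite $\theta$th moment for $\delta<N^{-1}\log2$. ∎

*Proof of Theorem 1.2(iii).* Take $D=30$, $\varepsilon=\frac1{10}$ and $\theta$ close to $1$. Since $\chi=\infty$, there is an $\ell$ with $b^2\chi(\ell)\ge A$. By Lemma 3.2(ii), Proposition 4.1 applies to some large $N$. Now use (4.1). ∎

*Proof of Theorem 1.3.* Argue in the same way, using Lemma 3.2(i) and $D=5(d+1)/a$. The constant $A$ depends only on $a$ and $d$. The last assertion follows from Theorem 1.2(ii), because $b\asymp\sigma\asymp\beta$ for small $\beta$. ∎

*Proof of the lower bound in (1.4).* For small $\beta$ and a large enough constant $A'$, the choice $\ell=\ell(A'\beta^{-2})$ gives $b^2\chi(\ell)\ge A$. By Lemma 3.2(i), we may take $N$ to be the larger of $\lceil U(\ell)^{1/(1-4\varepsilon)}\rceil$ and a constant independent of $\beta$. Then $\Delta(\beta)\ge N^{-1}\log2$. Since $\varepsilon$ is arbitrary, the bound follows. ∎

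## 5. Disorder irrelevance: Proof of Theorem 1.2(i)–(ii) and the upper bound in Theorem 1.4

We return to $\xi_x=e^{\beta\omega_x}/M(\beta)$ and fix $\delta=\log M(\beta)-h>0$. A *path* is a sequence $x_0=0,x_1,\dots,x_m$, with $m\ge1$ and steps in the support of $K$. Its *weight* is
$$\prod_{i=0}^{m-1}e^\delta\xi_{x_i}K(x_{i+1}-x_i).$$
So $Z_n$ is the total weight of the paths that end at height $n$.

### 5.1. A criterion for localization

**Lemma 5.1.** *Let $\mathcal P=\mathcal P(\omega)$ be a nonempty subset of a fixed finite set of paths, such that no path in $\mathcal P$ is an initial segment of another. Let $w_y$ be the total weight of the paths in $\mathcal P$ that end at $y$, and put $w:=\sum_yw_y$. Suppose that each $w_y/w$ depends only on the charges at heights below $t(y)$. If $\mathbb E(\log w)>0$, then $f^{\rm que}(\beta,h)>0$.*

*Proof.* Put $\Xi_0:=1$ and $\Xi_k:=\sum_yw_y\,\Xi_{k-1}^{y}$, where the superscript denotes translation of the charges by $y$. The variable $\Xi^y_{k-1}$ depends only on heights at least $t(y)$, so it is independent of $w_y/w$. Jensen's inequality gives
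$$\mathbb E(\log\Xi_k)\ge\mathbb E(\log w)+\sum_y\mathbb E\Big(\frac{w_y}w\log\Xi^y_{k-1}\Big)=\mathbb E(\log w)+\mathbb E(\log\Xi_{k-1}).$$
Hence $\mathbb E(\log\Xi_k)\ge k\,\mathbb E(\log w)$.

Each path is counted at most once in $\Xi_k$. So $\Xi_k\le\sum_{n\le Ck}Z_n$ and $\mathbb E(\Xi_k)\le e^{C'k}$. The positive parts of $k^{-1}\log\Xi_k$ are therefore uniformly integrable. By the reverse Fatou lemma, $\limsup_kk^{-1}\log\Xi_k>0$ with positive probability. This forces $f^{\rm que}>0$. ∎

### 5.2. The second moment regime

**Proposition 5.2.** *If $\sigma^2\chi(\ell)<1$, then $\Delta(\beta)\le C/U(\ell)$. The constant $C$ depends only on upper bounds for*
$$\sigma^2,\qquad C_0:=\frac{1+\sigma^2}{1-\sigma^2\chi(\ell)},\qquad\gamma:=\max\Big\{\mathbb E(\xi_0^{-1}),\ \frac{\mathbb E(\xi_0^{-1})-1}{\sigma^2}\Big\}.$$

*Proof.* Consider the martingale
$$Y_j:=\mathbf E\Big(\prod_{i:\,t(\tau_i)\le j}\xi_{\tau_i}\Big),\qquad-1\le j\le\ell.$$
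Expanding in the variables $\xi_x-1$ gives $\mathbb E(Y_\ell^2)\le C_0$. We can write
$$Y_j/Y_{j-1}=1+G_j,\qquad G_j=\sum_{t(x)=j}q_x(\xi_x-1).$$
Here the $q_x\ge0$ depend only on heights below $j$, and $\sum_{t(x)=j}q_x\le1$. The conditional variance of $G_j$ is $Q_j:=\sigma^2\sum_{t(x)=j}q_x^2\le\sigma^2$.

*Step 1: $\mathbb E(\sum_jQ_j)\le C$.* Condition on the charges up to a stopping time $S$, and put $R_j:=Y_j/Y_S$ for $j\ge S$. Split according to the first point of $\tau$ above height $S$. This exhibits $R_\ell$ as a convex combination of variables with mean $1$ and second moment at most $C_0$. In particular,
$$\mathbb E\Big(\sum_{j>S}R_{j-1}^2Q_j\Big)\le C_0,\qquad\mathbb P(R_\ell\ge\tfrac12)\ge\frac1{4C_0}.$$

Let $\rho:=1/(16C_0)$. Optional stopping gives $\mathbb P(\min_jR_j\le\rho,\ R_\ell\ge\frac12)\le2\rho$. So $\min_jR_j>\rho$ with probability at least $2\rho$. Put $J:=C_0\rho^{-3}$. By Markov's inequality, $\sum_{j>S}Q_j\le J$ with conditional probability at least $\rho$.

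Restart each time the running sum of the $Q_j$ has increased by more than $J$. This gives $\mathbb E(\sum_jQ_j)\le(J+\sigma^2)/\rho$.

*Step 2: $\mathbb E(\log Y_\ell)\ge-C$.* We have $\log(1+G)\ge G-G^2/(1+G)$. By convexity,
$$\frac1{1+G_j}\le1-\sum_yq_y+\sum_y\frac{q_y}{\xi_y},$$
where $y$ ranges over height $j$. Conditionally on the lower heights,
$$\mathbb E(G_j^2/\xi_y)=\mathbb E(\xi_0^{-1})\,\sigma^2\sum_{x\ne y}q_x^2+[\mathbb E(\xi_0^{-1})-1]\,q_y^2\le\gamma Q_j.$$
Hence $\mathbb E(\log Y_\ell)\ge-\gamma\,\mathbb E(\sum_jQ_j)$, and Step 1 applies.

*Step 3: The reward.* Let $L$ be the number of points of $\tau$ with height at most $\ell$, so that $\mathbf E(L)=U(\ell)$. The sequence $i\mapsto\mathbf P(t(\tau_i)\le\ell)$ is nonincreasing and submultiplicative. This implies
$$\mathbf P(L\le k)\le k/U(\ell).$$
Take $k:=\lfloor U(\ell)/(32C_0)\rfloor$. With probability at least $1/(8C_0)$, we have $Y_\ell\ge\frac12$ while the contribution of $\{L\le k\}$ to $Y_\ell$ is at most $\frac14$. On this event, the mean $\langle L\rangle$ of $L$ under the Gibbs measure associated with $Y_\ell$ is at least $(k+1)/2$. So $\mathbb E\langle L\rangle\ge cU(\ell)$, with $c=c(C_0)>0$.

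Let $w$ be the total weight of the paths stopped at their first point above height $\ell$. By Jensen's inequality,
$$\mathbb E(\log w)\ge\mathbb E(\log Y_\ell)+\delta\,\mathbb E\langle L\rangle\ge-C+c\,\delta\,U(\ell).$$
If the right side is positive, then by monotone convergence some finite family of these paths also has $\mathbb E(\log w)>0$. Lemma 5.1 applies to that family. ∎

*Proof of Theorem 1.2(ii).* If $\sigma^2\chi<1$, let $\ell\to\infty$ in Proposition 5.2. The constant stays bounded and $U(\ell)\to\infty$. ∎

*Proof of the upper bound in (1.4).* Each height contributes at most $1$ to $\chi(\cdot)$. So $\ell=\ell(\frac12\beta^{-2})$ satisfies $\sigma^2\chi(\ell)\le\frac23$ for small $\beta$. Also $\mathbb E(\xi_0^{-1})=M(\beta)M(-\beta)=1+O(\beta^2)$, so $\gamma$ stays bounded. Now apply Proposition 5.2. ∎

### 5.3. Infinite Rényi entropy

*Proof of Theorem 1.2(i).* We verify the hypothesis of Lemma 5.1 for an arbitrary $\delta>0$.

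*Step 1: A profitable block.* Choose a finite set $F$ of steps and a number $B$ such that
$$e^\delta K(F)\,\mathbb E(\xi_0\wedge B)>1.$$
Consider the paths with $m$ steps in $F$, with $\xi$ replaced by $\xi\wedge B$. Their total weight is at most $e^{Cm}$, and its mean grows exponentially in $m$. They have only polynomially many endpoints.

For large $m$ there is therefore an endpoint $x$, and an integer $s\in[0,Cm]$, such that the weight of these paths from $0$ to $x$ is at least $e^s$ with probability at least $4e^{-s}$. Let $\Lambda$ be the total weight of the same paths with the original $\xi$. We conclude that there is a $p\in(0,\frac12]$ with
$$\mathbb P(\Lambda\ge e^s)\ge p,\qquad e^s\ge2/p.$$
Fix $m,x,s,p$. Then fix $\varepsilon>0$ so small that
$$3\varepsilon\log(1/p)<(1-3\varepsilon)\log2.\tag{5.1}$$

*Step 2: Many places to look for it.* Since (R) fails, there are arbitrarily small $\kappa$ for which
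$$|\{y:K(y)\ge\kappa\}|\ge\kappa^{-(1-\varepsilon)}.$$
Otherwise a dyadic summation would give $\sum_yK(y)^{1-\varepsilon/2}<\infty$. For such a $\kappa$, put
$$j:=\Big\lfloor(1-3\varepsilon)\frac{\log\kappa}{\log p}\Big\rfloor.$$

Call $y$ *good* if the translates of $\Lambda$ by $y,y+x,\dots,y+(j-1)x$ are all at least $e^s$. These translates use disjoint heights, so $y$ is good with probability at least $p^j\ge\kappa^{1-3\varepsilon}$. Whether $y$ is good depends only on a box of side $O(j)$ around $y$.

For small $\kappa$ we can select at least $\kappa^{-(1-2\varepsilon)}$ *candidates* $y$, all with $K(y)\ge\kappa$ and with disjoint boxes. The probability that no candidate is good is at most $\exp(-\kappa^{-\varepsilon})$.

*Step 3: The strategy.* Order the candidates by height, breaking ties arbitrarily. Choose the first good one, or the last one if none is good, and call it $y$. Let $\mathcal P$ consist of the paths that jump to $y$ and then cross the $j$ blocks, each in $m$ steps from $F$, to reach $y+jx$.

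All these paths have the same number of steps. The event that a given candidate $y$ is chosen depends only on heights below $t(y+jx)$. So the structural assumptions of Lemma 5.1 hold.

If the chosen candidate is good, then $w\ge e^\delta\xi_0\,\kappa\,e^{js}$. Otherwise, bound the weight of the blocks from below by that of one fixed path, whose logarithm has $L^2$ norm $O(j)$. The Cauchy–Schwarz inequality then gives
$$\mathbb E(\log w)\ge\delta+\mathbb E(\log\xi_0)+\log\kappa+js-O(j)\exp(-\tfrac12\kappa^{-\varepsilon}).$$
Finally,
$$\log\kappa+js\ge j\log2-3\varepsilon\log(1/\kappa)-\log(1/p).$$
By (5.1), this tends to infinity as $\kappa\downarrow0$. Hence $\mathbb E(\log w)>0$ for a suitable $\kappa$. ∎

## 6. Applications: Proof of Corollaries 1.5 and 1.6

Throughout this section $d=0$. Wald's identity and the Cauchy–Schwarz inequality give
$$U(\ell)\asymp\frac{\ell}{\mathbf E(\tau_1\wedge\ell)},\qquad\chi(\ell)\ge\frac{(U(\ell)-1)^2}{\ell}.\tag{6.1}$$

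*Proof of Corollary 1.5.* If $\alpha>0$, then (1.5) implies (M$_a$) for $a<\alpha\wedge1$. So (i) follows from Theorem 1.2(iii).

For (ii), (6.1) gives $U(\ell)=\ell^{\bar\alpha+o(1)}$ and $\chi(\ell)\ge\ell^{2\bar\alpha-1+o(1)}$. If $\alpha\ge1$, the matching upper bound is $\chi(\ell)\le\ell$. If $\alpha<1$, Parseval's identity gives
$$e^{-2}\chi(\ell)\le\frac1{2\pi}\int_{-\pi}^\pi\Big|1-\sum_nK(n)e^{-n/\ell+ins}\Big|^{-2}ds.$$
The real part of the expression inside the modulus is $\sum_nK(n)(1-e^{-n/\ell}\cos ns)$.

Put $r:=|s|\vee\ell^{-1}$. In the last sum the bracket is nonnegative, and it is bounded away from $0$ for a fixed fraction of the integers $n$ of order $1/r$. By (1.5), the sum is at least $c_\varepsilon r^{\alpha+\varepsilon}$. Hence $\chi(\ell)\le\ell^{2\alpha-1+o(1)}$.

It follows that $\mathcal N(s)=s^{\bar\alpha/(2\bar\alpha-1)+o(1)}$, and Theorem 1.4 gives the claim. ∎

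*Proof of Corollary 1.6.* Put $\xi_j:=z_{-j}^2$. Iterating (1.6) shows that every solution satisfies
$$v_0\ge a_0\sum_{N\ge0}W_N.$$
Conversely, if this series converges a.s., then its translates define a strictly stationary solution. So a solution exists if and only if $\sum_NW_N<\infty$ a.s.

Sections 2–4 used only that $\xi$ is nonnegative, nonconstant and of mean $1$. Proposition 4.1 and Lemma 3.2 therefore give convergence in two cases:

- when (R) holds and $\chi=\infty$;
- when (M$_a$) holds and $b^2\chi>A(a,0)$.

In the other direction, suppose that $\operatorname{Var}(\xi_1)\chi<1$. Then $\mathbb E(W_N^2)\le(1-\operatorname{Var}(\xi_1)\chi)^{-1}$ for all $N$. By the Paley–Zygmund inequality, with positive probability $W_N\ge\frac12$ infinitely often, so the series diverges. Whenever $\chi<\infty$, some nondegenerate noise satisfies this variance condition. This proves the first assertion.

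For FIGARCH we have $\sum_nu(n)s^n=(1-s)^{-\alpha}$. Thus $\chi=\infty$ for $\alpha\ge\frac12$, and
$$\chi=\frac{\Gamma(1-2\alpha)}{\Gamma(1-\alpha)^2}-1\qquad\text{for }\alpha<\tfrac12.$$
This increases to infinity as $\alpha\uparrow\frac12$, and (M$_{1/4}$) holds for $\alpha>\frac14$. This proves (i).

The same formula proves (ii). For Gaussian noise $\operatorname{Var}(z_0^2)=2$, and $\chi<0.47$ at $\alpha=\frac13$. ∎
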